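\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\Qb{\overline{\mathbb Q}}
\def\cM{\overline{\mathcal M}}\def\M{\overline{\mathfrak M}}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cV{\mathcal V}
\def\fB{\mathfrak B}\def\fh{\mathfrak h}\def\E{\mathbf e}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\la{\lambda}
\def\si{\sigma}\def\ze{\zeta}\def\ve{\varepsilon}
\def\Ga{\Gamma}\def\Om{\Omega}\def\Si{\Sigma}\def\La{\Lambda}
\def\lra{\longrightarrow}
\def\CH{\textnormal{CH}}\def\ev{\textnormal{ev}}\def\st{\textnormal{st}}
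\def\fgt{\textnormal{fgt}}\def\pr{\textnormal{pr}}\def\pt{\textnormal{pt}}
\def\ch{\textnormal{ch}}\def\AJ{\textnormal{AJ}}\def\Gal{\textnormal{Gal}}

\begin{document}

\title{Universality of Gromov-Witten Cycles\\ for Rational Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every algebraic cycle on the moduli space of stable pointed curves which lies over a single smooth curve can be extracted, by tautological operations, from virtual classes of moduli spaces of unpointed stable maps to rational varieties. In every sufficiently large genus, the virtual classes of rational varieties over number fields span an infinite-dimensional space, even modulo algebraic equivalence. If non-ambient insertions are allowed, the same happens in genus~6 within a single family of non-negative toric complete intersections. The main tool is the genus~0 two-point function, used as a correspondence.
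\end{abstract}

\tableofcontents

\section{Introduction}

The genus~0 two-point functions of non-negative toric complete intersections are explicit transforms of hypergeometric series \cite{Po2}. For projective Calabi-Yau complete intersections, formulas of this kind lead to the genus~1 Gromov-Witten (GW) invariants \cite{Z,Po1}. These numbers are degrees of algebraic cycles on moduli spaces of curves, and the cycles themselves have been expected to lie in a small explicit ring. In this paper we use two-point functions to show that GW cycles instead see all cycles on all powers of all curves.

We work over an algebraically closed field $k\subset\C$. Varieties are smooth, connected, and projective. Chow groups have rational coefficients unless stated otherwise. For a variety $X$, a class $\be\in H_2(X;\Z)$, and $2g-2+n>0$, let
$$\st:\M_{g,n}(X,\be)\lra\cM_{g,n},\qquad \ev:\M_{g,n}(X,\be)\lra X^n$$
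be the stabilization and evaluation morphisms. The \textsf{GW cycle} with insertion $\Theta\in\CH^*(X^n)$ is
\begin{equation}\label{GW_e}
\Om^X_{g,n,\be}(\Theta)\equiv\st_*\big(\ev^*\Theta\cap[\M_{g,n}(X,\be)]^{vir}\big)\in\CH^*(\cM_{g,n}).
\end{equation}
We call it \textsf{split} if $\Theta=\ga_1\times\ldots\times\ga_n$ with $\ga_i\in\CH^*(X)$. For $n=0$ and $\Theta=1$, we obtain the push-forward $\Om^X_{g,\be}\in\CH^*(\cM_g)$ of the virtual class itself. Let
$$\cV_g\subset\CH^*(\cM_g)$$
be the span of the classes $\Om^X_{g,\be}$ over all rational varieties $X$ and all $\be$.

Levine and Pandharipande \cite{LP} proposed that push-forwards of virtual classes are tautological in cohomology. This is known, with arbitrary insertions, for curves \cite{J}, for projective complete intersections \cite{ABPZ}, and for many toric complete intersections \cite{MR}. In 2010 Pandharipande speculated that for $k=\Qb$ the same holds in the Chow ring; see the introduction of \cite{MR}. Maulik and Ranganathan proved the Chow statement for complete intersections in products of projective spaces, with insertions restricted from the ambient space \cite[Theorem~A]{MR}.

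\subsection{Some results}

Consider the gluing, forgetful, and relabeling morphisms and the projections between products of the spaces $\cM_{g,n}$. A \textsf{tautological operation} is a $\Q$-linear combination of compositions of push-forwards and pull-backs by these morphisms and of multiplications by tautological classes. Such operations preserve algebraic equivalence. By \cite[Appendix~A]{GP}, they also preserve tautological classes.

\begin{thm}\label{univ_thm}
Let $C$ be a smooth curve of genus $g\ge1$ and $n\ge2$. Let $\ze\in\CH^*(\cM_{g,n})$ be the class of any cycle supported on the locus of curves with a component isomorphic to $C$. Then there are finitely many rational varieties $X_i$, classes $\be_i$, genera $G_i\ge2$, and tautological operations $T_i$ such that
$$\ze=\sum_i T_i\big(\Om^{X_i}_{G_i,\be_i}\big).$$
\end{thm}

\begin{thm}\label{inf_thm}
Let $k=\Qb$. For every sufficiently large $G$, the image of $\cV_G$ in the Chow ring of $\cM_G$ modulo algebraic equivalence is infinite-dimensional.
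\end{thm}

The tautological ring of $\cM_G$ is finite-dimensional. Thus, Pandharipande's speculation fails, and it continues to fail if we both pass to algebraic equivalence and replace the tautological ring by any other finite-dimensional space.

Fix a pencil of plane cubics over $\Q$ with nine distinct base points and twelve nodal members. In Example~\ref{ci_eg} we attach to each smooth member $C$ a threefold $Y_C$. It is a complete intersection in $\P^2\times\P^1\times\P^1\times\P^2$ with nef anticanonical class.

\begin{thm}\label{ci_thm}
Let $k=\Qb$. If $p\equiv3\pmod 4$ is a sufficiently large prime and $C$ has complex multiplication by the integers of $\Q(\sqrt{-p})$, then some split genus~$6$ GW cycle of $Y_C\times Y_C$ is not algebraically equivalent to a tautological class. For some fixed $n$, the split GW cycles of these sixfolds on $\cM_{6,n}$ span an infinite-dimensional space modulo algebraic equivalence.
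\end{thm}

In particular, the restriction to ambient insertions in \cite[Theorem~A]{MR} is necessary even for split cycles. The three theorems follow from the propositions of Section~\ref{stat_sec}.

\begin{rmk}
The non-trivial classes behind Theorems~\ref{inf_thm} and~\ref{ci_thm} are Heegner cycles for the cusp form of weight~12. Our proof of their non-triviality follows the method of Schoen \cite{Sc}, as developed for Kuga-Sato varieties in \cite{BDLP,Li}. Heegner cycles on $\cM_{1,n}$ also appear in \cite{CKP}. They are GW cycles of an elliptic curve for trivial reasons if arbitrary $\Theta$ is allowed in~\eqref{GW_e}. The point of this paper is that $\Theta$ can first be split and then be absorbed into the target.
\end{rmk}

\begin{rmk}
The Heegner cycles are homologically trivial, so our results do not decide the cohomological conjecture of \cite{LP}. We also do not bound the dimensions of the varieties in Theorem~\ref{inf_thm}, and we do not know whether they can be chosen Fano.
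\end{rmk}

\subsection{Outline of the paper}

Section~\ref{overview_sec} recalls the properties of GW cycles that we use and proves three general lemmas. Section~\ref{explicit_sec} constructs the targets and the Heegner cycles and states four propositions about them. The theorems are deduced from these propositions in Section~\ref{outline_sec}. The rest of Section~\ref{pfs_sec} proves the propositions.

\section{Overview of Gromov-Witten cycles}\label{overview_sec}

\subsection{Standard properties}

We view $\Om^X_{g,n,\be}$ as a correspondence in $\CH^*(\cM_{g,n}\times X^n)$. In particular, for $\ga\in\CH^*(X)$ we have the \textsf{two-point cycle}
$$\Om^X_{0,3,\be}(\cdot,\cdot,\ga)\in\CH^*(X\times X).$$
If $\be=0$, this is the push-forward of $\ga$ by the diagonal.

For a stable graph $\Ga$ of genus $g$ with $n$ legs, let $\xi_\Ga:\cM_\Ga\equiv\prod_v\cM_{g_v,n_v}\lra\cM_{g,n}$ be the gluing morphism. A \textsf{decoration} of $\Ga$ assigns a curve class $\be_v$ to each vertex and a class $\ga_i\in\CH^*(X)$ to each leg. It determines a class $\Om_\Ga(\be_\bullet;\ga)\in\CH^*(\cM_\Ga)$, obtained from $\prod_v\Om^X_{g_v,n_v,\be_v}$ by inserting $\ga_i$ at the legs and the diagonal at the edges.

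The first three facts below are proved for Chow correspondences in \cite{BM,Be1,Be2}.
\begin{enumerate}[label=(GW\arabic*),leftmargin=*]
\item\label{div_it} For a divisor class $D$,
$$\Om^X_{g,n+1,\be}(\Theta\times1)=\fgt^*\Om^X_{g,n,\be}(\Theta),\qquad
\fgt_*\Om^X_{g,n+1,\be}(\Theta\times D)=(D\cdot\be)\,\Om^X_{g,n,\be}(\Theta).$$
\item\label{split_it} $\xi_\Ga^*\Om^X_{g,n,\be}(\ga_1\times\ldots\times\ga_n)$ is the sum of $\Om_\Ga(\be_\bullet;\ga)$ over all effective decompositions $\be=\sum_v\be_v$.
\item\label{prod_it} If $H_1(X';\Z)=0$, then $\Om^{X\times X'}_{g,n,(\be,\be')}$ is the product of the pull-backs of $\Om^X_{g,n,\be}$ and $\Om^{X'}_{g,n,\be'}$.
\item\label{conc_it} Suppose every stable map $f$ of class $\be$ has image in a smooth subvariety $D\subset X$ and satisfies $H^0(f^*N_{D/X})=0$. The moduli spaces for $X$ and $D$ then agree, and the virtual class for $X$ is that for $D$ capped with the Euler class of $R^1\pi_*f^*N_{D/X}$. Here $\pi$ is the universal curve. This is the usual comparison of obstruction theories.
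\item\label{rel_it} For a family $\Si\lra B$ of prestable pointed curves of genus $g$, let $\Pi:\cQ_d\lra B$ be the space of genus $g$ stable maps of degree $(1,d)$ to the fibers of $\Si\times\P^N$, with marked points lying over the marked points of $\Si$. The morphism $\Pi$ is proper. It has a virtual pull-back $\Pi^!$ of relative dimension $(N+1)d-N(g-1)$, which is compatible with base change and with splitting $\Si$ at nodes. If $B=\M_{g,n}(X,\be)$, then
$$\cQ_d=\M_{g,n}(X\times\P^N,(\be,d)),\qquad[\cQ_d]^{vir}=\Pi^![B]^{vir};$$
see the proof of the product formula in \cite{Be2}, and \cite{Ma}.
\end{enumerate}

\subsection{Isolating degrees and boundary divisors}

\begin{lmm}\label{isolate_lmm}
Let $X$ be rational and $(\Ga,\be_\bullet,\ga)$ be a decorated graph of total class $\be$. There are finitely many $c_s\in\Q$ and graphs $\Ga_s$, obtained from $\Ga$ by adding legs decorated with divisor classes, such that
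$$\Om_\Ga(\be_\bullet;\ga)=\sum_sc_s\,\fgt_*\,\xi_{\Ga_s}^*\,\Om^X_{g,n_s,\be}(\ga\times D_s).$$
Here $D_s$ is the exterior product of the added divisor classes and $\fgt$ drops the added legs.
\end{lmm}

\begin{proof}
Since $X$ is rational, divisors separate the elements of $H_2(X;\Z)$. There are finitely many effective decompositions $\be=\sum\be'_v$. Choose a polynomial in the numbers $D\cdot\be'_v$ which equals~1 on the given decomposition and~0 on the others. By \ref{div_it} and \ref{split_it}, adding a leg with the class $D$ at $v$ and then forgetting it multiplies $\Om_\Ga(\be'_\bullet;\ga)$ by $D\cdot\be'_v$. Take one graph $\Ga_s$ for each monomial of the polynomial.
\end{proof}

For $I\subset\{1,\ldots,n\}$, let $\de_{h,I}$ be the boundary divisor with genus $h$ and marked points $I$ on one side.

\begin{lmm}\label{bdry_lmm}
If $|I|,|I^c|\ge2$ and $N>g$, then each $\de_{h,I}$ is a linear combination of split GW cycles of $\P^N$ on $\cM_{g,n}$.
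\end{lmm}

\begin{proof}
Since $\CH^1(\cM_{g,n})=H^2(\cM_{g,n};\Q)$, it suffices to prove this in complex cohomology. Set the Novikov variable to~1 and let $\ze$ be a primitive $(N+1)$-st root of unity. The idempotents of the quantum cohomology of $\P^N$ and their norms are
$$\ve_i=\frac1{N+1}\sum_{l=0}^N\ze^{-il}H^l,\qquad(\ve_i,\ve_i)=\frac{\ze^i}{N+1}.$$
By the Givental-Teleman theorem \cite{T}, the GW classes are obtained from their degree~0 parts by the action of a matrix series $1+R_1z+\ldots$. It satisfies $[R_1,c_1*]=\pm\mu$, where $\mu(H^l)=(l-N/2)H^l$. For $i\ne0$, the number $(\ve_i,R_1\ve_0)$ is therefore a nonzero multiple of $\sum_ll\ze^{il}\neq0$.

Insert $\ve_i$ at $I$ and $\ve_0$ at $I^c$. The part in $H^2$ consists of the terms linear in $R_1$. A vertex carrying two different idempotents contributes zero. Since $|I|,|I^c|\ge2$, this eliminates the $\psi$-terms, the $\kappa$-term, and all boundary terms other than $\de_{h,I}$. A genus $h$ vertex with all insertions $\ve_i$ contributes $(\ve_i,\ve_i)^{1-h}$. We thus obtain a nonzero multiple of $\sum_{h=0}^g\ze^{-ih}\de_{h,I}$. Taking $i=1,\ldots,g+1$ gives an invertible Vandermonde system.
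\end{proof}

\subsection{Concave invariants with fixed domain}

For a $K$-theory class $K$, let $\E_\la(K)=\sum_l\la^{\textnormal{rk}\,K-l}c_l(K)$. Given $1\le r\le N$, set
$$P(u)=\prod_{j=0}^{r-1}(\la_j-u),\qquad F(u)=u^{N+1}-qP(u).$$
The next statement is a formula of Vafa-Intriligator type.

\begin{lmm}\label{fixed_lmm}
Let $\Si$ be a smooth stable $n$-pointed curve of genus $g\ge1$, and let $L_0,\ldots,L_{r-1}$ be line bundles on $\Si$ of degrees $-e_j\le0$. With $f$ denoting the universal map to $\P^N$,
\begin{equation}\label{fixed_e}\begin{split}
\sum_{d\ge0}q^d\int_{[\cQ_d]^{vir}}\prod_j\E_{\la_j}\big(-R\pi_*(L_j\otimes f^*\cO(-1))\big)\prod_{i=1}^n\ev_i^*(-H)\qquad\quad&\\
=\sum_{F(u)=0}\big(F'(u)P(u)\big)^{g-1}(-u)^n\prod_j(\la_j-u)^{e_j}.&
\end{split}\end{equation}
\end{lmm}

For $d>0$, the classes $-R\pi_*(\ldots)$ are vector bundles. The integrals are then polynomials in $\la$, and $\la$ may be specialized freely.

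\begin{proof}
The stack of prestable pointed curves with line bundles of given total degrees is connected. We may thus replace $\Si$ by $\Si$ with $e_j$ rational tails attached for each $j$, where $L_j$ has degree $-1$ on these $e_j$ tails and is trivial elsewhere.

Let $V=\bigoplus_jL_j\otimes f^*\cO(-1)$, and split off one of the tails belonging to $j$ at its node $x$. The tail contributes an insertion at $x$, namely the push-forward to $\P^N$ of the equivariant Euler class of $R^1\pi_*(V|_{\rm tail}(-x))$. This insertion is homogeneous of degree~1, where $\deg q=N+1-r$. Its $q^0$-term is $\la_j-H$. In positive degree, $V|_x$ is a subbundle of $R^1\pi_*(V|_{\rm tail}(-x))$. The other terms are thus divisible by $qP(H)$, which has degree $N+1>1$, and so they vanish.

The left-hand side of \eqref{fixed_e} is therefore a genus $g$ value of the topological field theory of the quantum cohomology of $\P^N$ twisted by the inverse Euler class of $\cO(-1)^{\oplus r}$; see \cite{CG}. The pairing in this ring is $\int ab/P(H)$, and all quantum corrections to products are divisible by $qP(H)$. For degree reasons $H^{*l}=H^l$ if $l\le N$. The line through two points gives $H*H^N=qP(H)$. Thus, the ring is defined by $F(H)=0$. For $l\le N$ and generic $\la$,
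$$\int_{\P^N}\frac{H^l}{P(H)}=-\sum_j\textnormal{Res}_{u=\la_j}\frac{u^l\,du}{u^{N+1}P(u)}=\sum_{F(u)=0}\frac{u^l}{F'(u)P(u)}.$$
The idempotent at a root $u$ therefore has norm $1/(F'(u)P(u))$, which gives \eqref{fixed_e}.
\end{proof}

\section{Explicit Gromov-Witten cycles}\label{explicit_sec}

\subsection{Notation and construction of the targets}

Let $C$ be a smooth curve of genus $g\ge1$. Choose a blowup $S$ of $\P^2$ containing $C$, and a smooth nef divisor $A\subset S$ transverse to $C$, such that $\cO_S(C+A)|_C$ is trivial. We allow $A$ to be empty.

Such a pair always exists. Blow up the nodes of a nodal plane model of $C$, and let $N'$ be the normal bundle of the proper transform. For $l$ large, blow up the points of a reduced divisor in $|N'\otimes\cO_{\P^2}(l)|$. Take $A$ to be the preimage of a general plane curve of degree $l$.

Put $L=\cO_C(-A)$ and $e=A\cdot C$. Let $W$ be the blowup of $S\times\P^1$ along $A\times0$ and $S_0\cong S$ be the proper transform of $S\times0$. The curve $C\subset S_0$ is the transverse intersection of $S_0$ with the preimage of $C\times\P^1$. Its normal bundle in $W$ is thus $L\oplus L$. Let $Y_C$ be the blowup of $W$ along $C$. The exceptional divisor is
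$$D=C\times\P^1,\qquad N_{D/Y_C}=L\boxtimes\cO(-1).$$
Let $\widehat Y_C$ be the blowup of $Y_C$ at a point of $S\times\infty$. For $Y=Y_C$ or $\widehat Y_C$ and $z\in\CH^*(C^n)$, we denote by $z^\sharp\in\CH^*(Y^n)$ the push-forward from $D^n$ of the pull-back of $z$.

\begin{eg}\label{ci_eg}
If $C$ is a smooth member of our pencil of cubics, we take $S\subset\P^2\times\P^1$ to be the total space of the pencil and $A$ to be empty. The blowup of $\P^1\times\P^1$ at a point is cut out of $\P^1\times\P^1\times\P^2$ by two bilinear equations. The threefold $Y_C$ is its fiber product with $S$ over $\P^1$. Thus, $Y_C\subset\P^2\times\P^1\times\P^1\times\P^2$ is a complete intersection of multi-degrees $(3,1,0,0)$, $(0,1,0,1)$, and $(0,0,1,1)$. Its anticanonical class is $(0,0,1,1)$ and its Euler characteristic is~24. Every elliptic curve occurs in the pencil.
\end{eg}

For a prime $p\equiv3\pmod4$, let $\tau_p=(1+\sqrt{-p})/2$ and $C_p=\C/(\Z+\Z\tau_p)$. This curve is defined over $\Qb$. Let $Z_p$ be the divisor on $C_p^2$ given by the graph of $\tau_p$ minus the graph of $\bar\tau_p$. We define
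\begin{equation}\label{heegner_e}
z_p=\sum_{\si\in S_{10}}\textnormal{sgn}(\si)\,\si_*\big(Z_p^{\times5}\big),\qquad
\fh_p=\Om^{C_p}_{1,11,1}\big(z_p\times[0]\big)\in\CH^6(\cM_{1,11}).
\end{equation}

\subsection{Statements}\label{stat_sec}

\begin{dfn}
A \textsf{connecting pair} for $X$ is a curve class $\be_0$ and a class $\eta_0\in\CH^*(X)$ such that $\Om^X_{0,3,\be_0}(\cdot,\cdot,\eta_0)=[X\times X]$. For $h\ge1$, a \textsf{genus $h$ pair} is a pair $(\be_h,\eta_h)$ such that $\Om^X_{h,1,\be_h}(\eta_h)$ is a nonzero multiple of $[\cM_{h,1}]$.
\end{dfn}

By \ref{prod_it}, pairs of either kind for two rational varieties give a pair for their product.

\begin{prp}\label{Y_prp}
Let $Y=Y_C$ or $\widehat Y_C$.
\begin{enumerate}[label=(\emph{\alph*}),leftmargin=*]
\item\label{conn_it} The threefold $Y$ has a connecting pair.
\item\label{loc_it} If $n\ge1$ and $\be=[C\times\pt]+(n+e+2g-2)[\pt\times\P^1]$, then
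$$\Om^Y_{g,n,\be}(z^\sharp)=(-1)^{g-1}\,\Om^C_{g,n,1}(z)\qquad\forall\,z\in\CH^*(C^n).$$
\item\label{pair_it} For every $h\ge1$, $\widehat Y_C$ has a genus $h$ pair with $\be_h\ne0$. In Example~\ref{ci_eg}, $(0,1)$ is a genus~$1$ pair for $Y_C$.
\end{enumerate}
\end{prp}

\begin{prp}\label{split_prp}
Let $Y$ be a rational variety with a connecting pair and a genus $g$ pair. Let $m\ge2$, $s\ge1$, $\Theta_1,\ldots,\Theta_s\in\CH^*(Y^m)$, and $\ga_1,\ldots,\ga_t\in\CH^*(Y)$. Then
$$\Om^Y_{g,ms+t,\be}(\Theta_1\times\ldots\times\Theta_s\times\ga_1\times\ldots\times\ga_t)$$
is a finite sum of tautological operations applied to split GW cycles of $Y^m$. These cycles have genus $g+s(m-1)$ and at least three marked points.
\end{prp}

\begin{prp}\label{remove_prp}
Let $n\ge3$, $1\le g<h_1<\ldots<h_n$, and $G=g+\sum h_i$. Let
$$\xi:\cM_{g,n}\times\prod_{i=1}^n\cM_{h_i,1}\lra\cM_G$$
be the gluing morphism.
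\begin{enumerate}[label=(\emph{\alph*}),leftmargin=*]
\item\label{inv_it} There is a tautological operation $T$ with $T(\xi_*(\ze\times1))=\ze$ for all $\ze\in\CH^*(\cM_{g,n})$.
\item\label{inV_it} Let $X$ be a rational variety with a connecting pair and with genus $h$ pairs such that $\be_h\ne0$ for all $h\ge1$. If $\ze$ is a split GW cycle of $X$, then $\xi_*(\ze\times1)\in\cV_G$.
\end{enumerate}
\end{prp}

\begin{prp}\label{heegner_prp}
The classes $\fh_p$ with $p$ sufficiently large are linearly independent modulo the sum of the tautological classes and the algebraically trivial classes.
\end{prp}

\section{Proofs}\label{pfs_sec}

\subsection{Outline}\label{outline_sec}

The argument has three steps. Proposition~\ref{Y_prp} moves a cycle from a curve to a rational threefold, Proposition~\ref{split_prp} splits its insertion, and Proposition~\ref{remove_prp} removes the marked points and insertions.

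\begin{proof}[Proof of Theorem~\ref{univ_thm}]
The space $\M_{g,n}(C,1)$ is the Fulton-MacPherson space $C[n]$, which is smooth of the expected dimension. It surjects onto the locus in the statement, so $\ze$ is pushed forward from $C[n]$. By \cite{FM}, $\CH^*(C[n])$ is generated over $\CH^*(C^n)$ by the boundary divisors. These are pull-backs of the divisors $\de_{0,I}$. It thus suffices to treat $\ze=\Om^C_{g,n,1}(z)$.

Apply Proposition~\ref{Y_prp}\ref{loc_it} to $\widehat Y_C$, and then Proposition~\ref{split_prp} with $(m,s,t)=(n,1,0)$. This expresses $\ze$ in terms of split GW cycles of $(\widehat Y_C)^n$. Proposition~\ref{remove_prp} applies to each of them.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{inf_thm} and~\ref{ci_thm}]
Let $Y_p$ be the threefold of Example~\ref{ci_eg} for a member isomorphic to $C_p$. By Proposition~\ref{Y_prp}\ref{loc_it}, $\fh_p$ is the antisymmetrization of
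$$\Om^{Y_p}_{1,11,\be}\big((Z_p^\sharp)^{\times5}\times[0]^\sharp\big).$$
Proposition~\ref{split_prp} with $(m,s,t)=(2,5,1)$ gives a finite sum
\begin{equation}\label{hp_e}
\fh_p=\sum_iT_i(\ze_{i,p}),
\end{equation}
where $\ze_{i,p}$ is a split GW cycle of $Y_p\times Y_p$ on $\cM_{6,n_i}$.

The numbers $n_i$ and the operations $T_i$ can be chosen independent of $p$. Indeed, the threefolds $Y_C$ form a smooth projective family. The class $D$ and the divisors pulled back from $S\times\P^1$ identify their lattices of curve classes. The graph and its curve classes in Section~\ref{split_sec} do not depend on~$p$. Curves of bounded degree in the members of the family lie in finitely many classes, so one interpolating polynomial in Lemma~\ref{isolate_lmm} works for all~$p$.

By \eqref{hp_e} and Proposition~\ref{heegner_prp}, for each large $p$ some $\ze_{i,p}$ is not algebraically equivalent to a tautological class. The other curves with complex multiplication by the same ring are Galois conjugates of $C_p$, so the conclusion holds for them as well. Furthermore, for some $i$ the classes $\ze_{i,p}$ span an infinite-dimensional space modulo algebraic equivalence. This proves Theorem~\ref{ci_thm}.

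The same argument applies with $\widehat Y_p$ in place of $Y_p$. Every large $G$ can be written as $6+h_1+\ldots+h_{n_i}$ with $6<h_1<\ldots<h_{n_i}$. By Proposition~\ref{remove_prp}, the classes $\xi_*(\ze_{i,p}\times1)$ lie in $\cV_G$ and still span an infinite-dimensional space modulo algebraic equivalence. This proves Theorem~\ref{inf_thm}.
\end{proof}

\subsection{Curves in the threefolds}

\begin{proof}[Proof of Proposition~\ref{Y_prp}]
\ref{conn_it} The birational morphism $Y\lra\P^2\times\P^1$ is an isomorphism over the complement of a subset of codimension at least two. Take two general points of $\P^2\times\P^1$ and a general curve $\ell\times\{t\}$, where $\ell$ is a line. A connected curve of degree $(1,1)$ meeting all three lies over the line in $\P^2$ determined by the two points. It is then the unique $(1,1)$-curve through three general points of a quadric surface. This curve is smooth, it counts with multiplicity one, and it misses the above subset.

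Let $\be_0$ be the class of its lift and $\eta_0$ be the pull-back of $[\ell\times\{t\}]$. Since $c_1(Y)\cdot\be_0=5$, the two-point cycle has codimension~0. We have just shown that its coefficient is~1.

\ref{loc_it} Let $d=n+e+2g-2$. The divisors $S_0+A$ and $C+A$ on $W$, with $A$ and $C$ pulled back from $S$, are nef and have degree~0 on $\be$. A connected curve of class $\be$ meets $D$, since $D\cdot\be=-e-d<0$. Each component of its image in $W$ has degree~0 on $S_0+A$. As $A$ is nef, such a component is either contained in $S_0$ or disjoint from it. The image is connected, so it lies in $S_0$. The same argument with $C+A$ shows that it lies in $C$. Thus, all stable maps of class $\be$ lie in $D$ and have degree $(1,d)$ there. Property~\ref{conc_it} applies to them.

The projection $D\lra C$ induces $\Pi:\M_{g,n}(Y,\be)\lra C[n]$. By the self-intersection formula,
$$\Om^Y_{g,n,\be}(z^\sharp)=\st_*\big(\ev^*z\cap\theta\big),\qquad
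\theta\equiv\Pi_*\Big(\prod_{i=1}^n\ev_i^*c_1(N_{D/Y})\cap[\M_{g,n}(Y,\be)]^{vir}\Big).$$
Since $c_1(Y)\cdot\be=2-2g+d-e=n$, the cycle $\theta$ has dimension $n$. It is therefore a multiple of $[C[n]]$. By \ref{rel_it}, the multiple is the coefficient of $q^d$ in \eqref{fixed_e} for $N=r=1$, $L_0=L$, and $\la_0=0$. In this case $F(u)=u^2+qu$. The root $u=0$ contributes nothing, and the root $u=-q$ contributes $(-q^2)^{g-1}q^{n+e}$.

\ref{pair_it} Let $x$ be the class of the exceptional plane of $\widehat Y_C\lra Y_C$ and $\ell$ be a line in this plane. Consider the quantum product involving only the multiples of $\ell$. Classes of positive degree pulled back from $Y_C$ restrict trivially to the plane, so they multiply classically and annihilate $x$ and $x^2$. Since $c_1\cdot\ell=2$, the only nonzero three-point invariant of positive degree is $\langle x,x^2,x^2\rangle_\ell=-1$. Thus,
$$x*x=x^2,\qquad x^{*3}=\pt-qx,\qquad x^{*4}=-qx^2.$$
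The quantum product applied to the diagonal is $\textnormal{Eu}=\chi(\widehat Y_C)\,\pt-2qx$.

Choose $c\in\{1,2\}$ so that $c+h$ is odd. Set $\be_h=\frac12(3h-3+c)\ell$ and $\eta_h=x^c$. The class $\Om_{h,1,\be_h}(\eta_h)$ has codimension~0. By \ref{split_it} applied to a trivalent graph, its coefficient is given by
$$\int x^c*\textnormal{Eu}^{*h}=(-2q)^h\int x^{*(c+h)}=(-2q)^h(-q)^{(c+h-3)/2}\neq0.$$
Finally, $\Om^Y_{1,1,0}(1)=\chi(Y)[\cM_{1,1}]$ for every $Y$, and $\chi(Y_C)=24$ in Example~\ref{ci_eg}.
\end{proof}

\subsection{Two-point cycles and split insertions}\label{split_sec}

\begin{proof}[Proof of Proposition~\ref{split_prp}]
Let $X=Y^m$, with points $x=(x_1,\ldots,x_m)$. Use the connecting pair on all factors but the $i$-th, and the pair $(0,1)$ on the $i$-th. By \ref{prod_it}, the resulting two-point cycle of $X$ is
$$U_i=\big[\{(x,x'):x_i=x_i'\}\big].$$
For $i\ne1$, let $U_i'$ be the two-point cycle of degree~0 whose insertion is the class of
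$$\{x:\ x_1=x_i,\ \ x_j=\pt\ \ \forall\,j\ne1,i\}\subset X.$$
Composing $U_i$, $U_i'$, and $U_1$ gives the correspondence
\begin{equation}\label{chain_e}
\big[\{(x,x'):x_i=x_1'\}\big].
\end{equation}
Thus, \eqref{chain_e} is realized by a decorated chain of trivalent vertices of genus~0. For $i=1$, we use the single vertex $U_1$.

We build a decorated graph $\Ga$ around a vertex $v_0$ of genus $g$ and class $(\be,\be_g,\ldots,\be_g)$. For each $l=1,\ldots,s$, take a trivalent tree of vertices of genus~0 and degree~0 with $m+1$ legs. Decorate one leg with $\Theta_l$, regarded as a class on $X$. Join the $i$-th of the remaining legs to $v_0$ by the chain~\eqref{chain_e}. The tree forces the $m$ chains to start at the same point of $X$. Together they therefore insert at $v_0$ the pull-back of $\Theta_l$ by
$$\pr_1^{\times m}:X^m\lra Y^m.$$
Finally, attach to $v_0$ legs decorated with $\pr_1^*\ga_1,\ldots,\pr_1^*\ga_t$, and one more leg decorated with $1\times\eta_g\times\ldots\times\eta_g$.

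The graph $\Ga$ has genus $g+s(m-1)$ and at least three legs, and $\cM_\Ga=\cM_{g,ms+t+1}$. By \ref{prod_it} and \ref{div_it}, its class is a nonzero multiple of the pull-back by $\fgt$ of the cycle in the statement. We recover this cycle by multiplying with the class of a section of $\fgt$ and pushing forward. The claim now follows from Lemma~\ref{isolate_lmm}.
\end{proof}

\subsection{Removing the insertions}

\begin{lmm}\label{ins_lmm}
Let $G\ge2$. The push-forward to $\cM_G$ of any split genus $G$ GW cycle of a rational variety $X$ lies in $\cV_G$.
\end{lmm}

\begin{proof}
For $\ga\in\CH^a(X)$, let $\kappa(\ga)$ be the operational class of degree $a-1$ on $\M_G(X,\be)$ obtained by integrating $\ga$ along the universal curve. The class in question is
\begin{equation}\label{kappa_e}
\st_*\big(\kappa(\ga_1)\ldots\kappa(\ga_n)\cap[\M_G(X,\be)]^{vir}\big).
\end{equation}
We induct on $n$, for all $X$ at once. We may assume that $\ga_1$ is the class of a subvariety $Z$ of codimension $a$. If $a\le1$ or $\be=0$, then $\kappa(\ga_1)$ is a constant. So let $a\ge2$ and let $\be\ne0$ be effective.

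\smallskip\noindent\emph{Step 1: new targets.}
Since $1-[\cO_X(-1)]$ is nilpotent, the group $K^0(X)$ is generated by arbitrarily negative twists of vector bundles. Thus, $[\cO_Z]=[V_1]-[V_0]$ for some bundles $V_0,V_1$ with globally generated duals. We have
\begin{equation}\label{ch_e}
\ch(V_1)-\ch(V_0)=\ga_1+\textnormal{terms of higher codimension}.
\end{equation}
The two bundles have the same rank $r$ and the same degree $-b$ on $\be$. After adding common summands, we may assume that $r\ge a$ and $b\ge2^a$. Set
$$N=r(2G-1)+b-G-a+1,\qquad R=r(2G-1)+b;$$
then $N\ge r$.

Let $X_i$ be the bundle of lines in $(V_i\boxtimes\cO(-1))\oplus\cO$ over $X\times\P^N$. It is a rational variety. Let $\be_i'$ be the class $(\be,G)$ in its zero section. An inclusion $V_i\subset\cO^M$ defines a morphism
$$X_i\lra\P\big((k^M\otimes k^{N+1})\oplus k\big),$$
which contracts every connected curve of class $\be'_i$. One of its fibers is the zero section, and every other fiber lies over a single point of $\P^N$. Thus, all stable maps of class $\be'_i$ lie in the zero section. Property~\ref{conc_it} applies, with an obstruction bundle of rank $R$.

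\smallskip\noindent\emph{Step 2: a universal identity.}
Let $\fB$ be the stack of prestable genus $G$ curves with two vector bundles $V_0,V_1$ of rank $r$ and degree $-b$. Both $\fB$ and its universal curve $\pi:\Si\lra\fB$ are smooth and irreducible. We work on a sufficiently large open substack of finite type, with Chow groups as in \cite{Kr,BS}. Let $\Pi:\cQ_G\lra\fB$ be as in \ref{rel_it}, with universal curve $\pi':\Si'\lra\cQ_G$. Its relative virtual dimension is $N+G=R-a+1$. Define
$$K_i=-R\pi'_*\big(V_i\otimes f^*\cO(-1)\big),\qquad
\theta_i=\Pi_*\big(c_R(K_i)\cap\Pi^![\fB]\big)\in\CH^{a-1}(\fB).$$

The class $c_R$ is a polynomial in the components of the Chern character. Thus, $c_R(K_1)-c_R(K_0)$ lies in the ideal generated by the components of $\ch(K_1-K_0)$. By Grothendieck-Riemann-Roch,
$$\ch(K_1-K_0)=-\pi'_*\big(\ch(V_1-V_0)\,\textnormal{e}^{-f^*H}\,\textnormal{td}(T_{\pi'})\big).$$
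The bundles $V_i$ are pulled back by the proper morphism $\Si'\lra\Si$. The projection formula for this morphism gives
\begin{equation}\label{univ_e}
\theta_1-\theta_0=\sum_{j}\pi_*\big(\ch_j(V_1-V_0)\cdot\si_{a-j}\big)\qquad\textnormal{for some}\quad\si_l\in\CH^l(\Si).
\end{equation}
Here $\si_l=0$ for $l<0$, and $\si_0$ is a rational number $\nu$.

By \eqref{ch_e}, the pull-back of \eqref{univ_e} to $\M_G(X,\be)$ is $\nu\,\kappa(\ga_1)$. By \ref{conc_it} and \ref{rel_it}, $\nu$ times \eqref{kappa_e} is thus the difference of the analogous classes for $(X_1,\be_1')$ and $(X_0,\be_0')$, formed with the pull-backs of $\ga_2,\ldots,\ga_n$. The induction is complete once we show that $\nu\ne0$.

\smallskip\noindent\emph{Step 3: the constant.}
We evaluate \eqref{univ_e} on a constant family of smooth curves over $\P^{a-1}$, whose hyperplane class we denote by $y$. Take
$$V_i=\bigoplus_{j=0}^{r-1}L_{ij}\boxtimes\cO(j),\qquad\deg L_{ij}=-e_{ij}\le0,\qquad
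\sum_je_{ij}=b,\qquad e_{1j}-e_{0j}=(-1)^j\binom{a-1}j.$$
This is possible because $r\ge a$ and $b\ge2^a$. In cohomology,
$$\ch(V_1-V_0)=-\pt\times(1-\textnormal{e}^y)^{a-1}=\pm\,\pt\times y^{a-1}.$$
Thus, $\pm\nu$ is the degree of $\theta_1-\theta_0$. The degree of $\theta_i$ is the coefficient of $q^Gy^{a-1}$ in \eqref{fixed_e} with $n=0$, $\la_j=jy$, and $e_j=e_{ij}$. By homogeneity, we may set $q=1$.

As $y\to0$, exactly $r$ roots of $F$ are $O(y)$. They contribute $O(y^b)$ and can be ignored. The other $N+1-r$ roots tend to the solutions of $u^{N+1-r}=(-1)^r$. At such a solution,
$$F'(u)P(u)=(-1)^r(N+1-r)u^{N+r}.$$
The ratio of the summands for $i=1$ and $i=0$ at one of these roots is
$$\prod_j\Big(1-\frac{jy}u\Big)^{(-1)^j\binom{a-1}j}=1+(-1)^a(a-2)!\,\Big(\frac yu\Big)^{a-1}+O(y^a).$$
The total power of $u$ is $(N+r)(G-1)+b-a+1=G(N+1-r)$, so all these roots contribute equally. We conclude that $\nu=\pm(a-2)!\,(N+1-r)^G\ne0$.
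\end{proof}

\subsection{Removing the marked points}

The use of tails of large genus to transfer classes to $\cM_G$ goes back to Pikaart \cite{Pi}.

\begin{proof}[Proof of Proposition~\ref{remove_prp}]
\ref{inv_it} For $h\ge2$, the class $\la_h\la_{h-1}$ vanishes on every boundary stratum of $\cM_{h,1}$, while $\int_{\cM_{h,1}}\la_h\la_{h-1}\psi^{h-1}\neq0$; see \cite{F}. Define
$$T'(\al)=\pr_{1*}\Big(\xi^*\al\cdot\prod_{i=1}^n\la_{h_i}\la_{h_i-1}\psi^{h_i-2}\Big),$$
where the $i$-th factor is pulled back from $\cM_{h_i,1}$.

Let $\Ga_0$ be the graph of $\xi$. By \cite[Appendix~A]{GP}, $\xi^*\xi_*(\ze\times1)$ is a sum over stable graphs $\Ga$ with two contractions onto $\Ga_0$ such that no edge is contracted by both. The term of $\Ga$ is killed by the $\la$-classes unless the first contraction collapses no edge onto a tail. In that case, $\Ga$ has univalent vertices of genera $h_1,\ldots,h_n$.

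Since $g<h_1<\ldots<h_n$, descending induction on $i$ shows that the second contraction sends the vertex of genus $h_i$ to the $i$-th tail. By stability, this vertex is the entire preimage of the tail. Thus, $\Ga=\Ga_0$ and the two contractions agree. The remaining term is $(\ze\times1)\prod_i(-\psi_i-\psi_i')$, where $\psi'_i$ is the $\psi$-class of the $i$-th tail. For dimensional reasons only $\prod_i(-\psi_i')$ contributes. Hence $T'(\xi_*(\ze\times1))$ is a fixed nonzero multiple of $\ze$.

\ref{inV_it} Let $\ze=\Om^X_{g,n,\be}(\ga_1\times\ldots\times\ga_n)$. Decorate the central vertex of $\Ga_0$ with $\be$ and the $i$-th tail with $\be_{h_i}$. Subdivide the $i$-th edge by three trivalent vertices of genus~0. Starting from the center, decorate them and their legs with
$$(0,\ga_i),\qquad(\be_0,\eta_0),\qquad(0,\eta_{h_i}).$$
The composition of these three two-point cycles is $\ga_i\times\eta_{h_i}$. The class of the resulting decorated tree is thus a nonzero multiple of $\ze\times1$.

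Add two legs decorated with an ample divisor to each tail, and call the new tree $\Ga$. Since $\be_{h_i}\ne0$, \ref{div_it} shows that $\xi_*(\ze\times1)$ is a multiple of the push-forward of $\xi_{\Ga*}\Om_\Ga$ to $\cM_G$. By Lemma~\ref{isolate_lmm} and the projection formula, it is a linear combination of push-forwards to $\cM_G$ of classes
\begin{equation}\label{tree_e}
(\xi_{\Ga_s*}1)\cdot(\textnormal{a split GW cycle of }X).
\end{equation}

Every vertex of the tree $\Ga_s$ has valence at least three, counting legs. Its edges thus define distinct partitions of the legs, each with both parts of size at least two. These partitions and the genera on their two sides determine $\Ga_s$. A stable curve has at most one node of any such type, and the boundary has normal crossings. Therefore, $\xi_{\Ga_s*}1$ is the product of the corresponding divisors $\de_{h,I}$. By Lemma~\ref{bdry_lmm} and \ref{prod_it}, \eqref{tree_e} is a linear combination of split GW cycles of products of $X$ with projective spaces. Lemma~\ref{ins_lmm} concludes the proof.
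\end{proof}

\subsection{Heegner cycles}

Let $\Delta$ be the normalized cusp form of weight~12. We use the following published results.
\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{H11_it} The space $H^{11}(\cM_{1,11};\Q)$ has dimension~2 and Hodge types $(11,0)$ and $(0,11)$. Its $\ell$-adic realization is Deligne's representation attached to $\Delta$. The space $H^{11,0}$ is spanned by
$$\omega=\Delta(w)\,dw\wedge dz_1\wedge\ldots\wedge dz_{10},$$
where $z_1,\ldots,z_{10},0$ are the marked points on $\C/(\Z+\Z w)$; see \cite{CLP}.
\item\label{image_it} The image of $\Gal(\Qb/\Q)$ in this representation is open in $\textnormal{GL}_2(\Z_\ell)$ for all $\ell$ and contains $\textnormal{SL}_2(\Z_\ell)$ for almost all $\ell$ \cite{Se,SD}.
\item\label{bloch_it} For a variety $B$ defined over $\Q$, Bloch's map $\CH^j(B_{\Qb};\Z)_{\rm tors}\lra H^{2j-1}(B_{\Qb};\Q/\Z(j))$ is Galois-equivariant. On homologically trivial torsion cycles it agrees, up to sign, with the Abel-Jacobi map \cite{Bl}.
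\end{enumerate}

Let $B$ be a resolution of $\cM_{1,11}\times_{\cM_{1,1}}X_1(5)$ over $\Q$ which is an isomorphism away from the cusps. The pull-back of $\fh_p$ to $B$ is represented by an integral cycle $\widetilde\fh_p$. It is the sum, over the 24 points $P$ of order~5 on $C_p$, of the pull-backs of $z_p$ to the fibers over $(C_p,P)$. Its class is fixed by $\Gal(\Qb/K_p)$, where $K_p$ is the Hilbert class field of $\Q(\sqrt{-p})$.

By \ref{H11_it}, the periods of $\omega$ over $H_{11}(B;\Z)$ form a lattice $\La\subset\C$. Integrating $\omega$ over bounding chains defines a map $\AJ$ from homologically trivial integral cycles of codimension~6 to $\C/\La$. Since $\omega$ has type $(11,0)$, this map vanishes on algebraically trivial cycles.

\begin{lmm}\label{AJ_lmm}
There are $M\in\Z^{>0}$ and $c\in\C^*$ such that, for all $p$ and $p'$, the cycle $M(\widetilde\fh_p-\widetilde\fh_{p'})$ is homologically trivial and
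$$\AJ\big(M(\widetilde\fh_p-\widetilde\fh_{p'})\big)=c\,(I_p-I_{p'}),\qquad
I_p\equiv\int_{\sqrt p/2}^\infty\Delta\Big(\frac12+\textnormal{i}t\Big)\Big(\frac p4-t^2\Big)^5dt.$$
\end{lmm}

\begin{proof}
Consider the family of fibers of $\cM_{1,11}\lra\cM_{1,1}$ over the upper half-plane modulo $w\mapsto w+5$. It maps to $B$ in 24 ways, and each of them pulls $\omega$ back to the same form. It thus suffices to work with $z_p-z_{p'}$ in this family.

Let $\mathbb L$ be the local system of symmetric tensors in $H_1(\C/(\Z+\Z w);\Z)^{\otimes10}$. Sending a flat section $v$ to $P_v(w)=\int_vdz_1\wedge\ldots\wedge dz_{10}$ identifies $\mathbb L$ with a subgroup of finite index in the integer polynomials of degree at most~10. The monodromy acts by shifting $w$ by~5.

The endomorphisms $\tau_p$ and $\bar\tau_p$ have the same degree, so the class of $Z_p$ lies in $H_1\otimes H_1$. By the Koszul sign rule, the class of $z_p$ lies in $\mathbb L$. Let $\mathsf a,\mathsf b$ be the basis of $H_1$ with periods $1,w$. Multiplication by $\tau_p$ sends $\mathsf a$ to $\mathsf b$ and $\mathsf b$ to $\mathsf b-\frac{p+1}4\mathsf a$. The integral of $dz_1\wedge dz_2$ over the flat transport of its graph is therefore $-Q_p(w)$, where
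$$Q_p(w)=w^2-w+\frac{p+1}4.$$
For $\bar\tau_p=1-\tau_p$ it is $Q_p(w)$. Thus, $P_{z_p}=\pm\,10!\,2^5\,Q_p^5$, with a sign independent of $p$.

The difference $P_{z_p}-P_{z_{p'}}$ has degree at most~9. For a fixed $M$, the class $M([z_p]-[z_{p'}])$ is thus the variation of some $v\in\mathbb L$ under the monodromy. To bound $M(z_p-z_{p'})$, transport the two cycles up the line $\textnormal{Re}\,w=1/2$ to a height $t$. Then transport $v$ once around the horizontal circle at this height, and close up with a chain inside a fiber. The last chain contributes nothing. The horizontal contribution tends to~0 as $t\to\infty$, since $\Delta$ is a cusp form. The vertical contributions give the formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{heegner_prp}]
Let $\mathcal G$ be the closed second derived subgroup of $\Gal(\Qb/\Q)$. It fixes every $K_p$. Through \'etale cohomology, it acts on the torsion subgroup $\La\otimes\Q/\Z$ of $\C/\La$. By \ref{image_it}, its $\ell$-adic image contains an open subgroup of $\textnormal{SL}_2(\Z_\ell)$ for every $\ell$, and the whole group for almost every $\ell$. Its group of invariants $\Phi\subset\C/\La$ is therefore finite.

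Suppose $\fh_p$ and $\fh_{p'}$ are algebraically trivial, and let $\al=M(\widetilde\fh_p-\widetilde\fh_{p'})$. A multiple of $\al$ is then algebraically trivial as an integral cycle. The group of such cycles is divisible, so $\al=\al'+\al''$ with $\al'$ algebraically trivial and $\al''$ torsion. For $\si\in\mathcal G$, the cycle $\si\al''-\al''=\al'-\si\al'$ is algebraically trivial. By \ref{bloch_it} and Lemma~\ref{AJ_lmm},
\begin{equation}\label{Phi_e}
c\,(I_p-I_{p'})=\AJ(\al'')\in\Phi.
\end{equation}
The product formula for $\Delta$ shows that it is negative on the line $\textnormal{Re}\,w=1/2$. Thus, $I_p>0$, and $I_p\to0$ as $p\to\infty$. If infinitely many $\fh_p$ were algebraically trivial, the left-hand side of \eqref{Phi_e} would take arbitrarily small nonzero values. This is impossible, so $\fh_p$ is not algebraically trivial if $p$ is large.

Suppose now that such an $\fh_p$ is algebraically equivalent to a tautological class plus a linear combination of classes $\fh_{p_i}$ with $p_i\ne p$. Tautological classes are defined over $\Q$. Modulo algebraic equivalence, $\fh_p$ is thus fixed by both $\Gal(\Qb/K_p)$ and $\Gal(\Qb/K)$, where $K$ is the compositum of the fields $K_{p_i}$. The only prime ramified in $K_p$ is $p$, and $p$ is unramified in $K$. Hence $K\cap K_p=\Q$, and the two normal subgroups generate $\Gal(\Qb/\Q)$.

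On the other hand, complex conjugation preserves the curve $C_p$ and exchanges $\tau_p$ with $\bar\tau_p$. By \eqref{heegner_e}, it sends $\fh_p$ to $-\fh_p$. Thus, $\fh_p$ is algebraically trivial, which is a contradiction.
\end{proof}

\end{document}
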